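# Global existence and scattering for the two-dimensional Euler–Korteweg and Gross–Pitaevskii equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small, smooth, localized, irrotational perturbations of a stable constant state of the Euler–Korteweg system on $\mathbb R^2$ are global and scatter, for general pressure and capillarity laws. In particular, the constant solution of the planar Gross–Pitaevskii equation is asymptotically stable. Both statements were previously known in dimension at least three.

## 1. Introduction

The irrotational Euler–Korteweg system is
$$\partial_t\rho+\operatorname{div}(\rho\nabla\phi)=0,\qquad \partial_t\phi+\tfrac12|\nabla\phi|^2+g(\rho)=K(\rho)\Delta\rho+\tfrac12K'(\rho)|\nabla\rho|^2, \tag{1.1}$$
where $K>0$ and $g$ are smooth on $(0,\infty)$. We perturb a constant density at which $g'>0$. After normalization this density is $1$, and $g(1)=0$, $g'(1)=2$, $K(1)=1$.

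When $K=1/\rho$, the function $\psi=\sqrt\rho\,e^{i\phi/2}$ solves
$$i\partial_t\psi+\Delta\psi=\tfrac12g(|\psi|^2)\psi. \tag{1.2}$$
For $g=2(\rho-1)$ this is the Gross–Pitaevskii equation (GP).

### Previous results

- **GP in dimension $d\ge3$.** Gustafson, Nakanishi and Tsai proved small-data scattering for $d\ge4$ [11] and $d=3$ [13]. For $d=3$, Guo, Hani and Nakanishi [10] replaced spatial localization by angular regularity.
- **GP in the plane.** Finite-energy solutions are global [9]. Gustafson, Nakanishi and Tsai [12] constructed solutions with prescribed small scattering data at $t=\infty$. They left open whether small localized *initial* data disperse.
- **Euler–Korteweg.** Local well-posedness is due to Benzoni-Gavage, Danchin and Descombes [5]. Audiard and Haspot [4] proved small-data global existence and scattering for $d\ge3$. For $K=1/\rho$ there are global weak solutions in the plane [1]. For lifespan bounds see [3, 18].
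- **An obstruction.** In the plane there are travelling waves of arbitrarily small energy, for GP [6] and for (1.1) whenever $3+g''(1)/g'(1)\ne0$ [2]. So small energy does not imply scattering.

To our knowledge, small-data global regularity for general (1.1) and small-data scattering for the GP Cauchy problem have remained open in the plane. We prove both.

### Results

Put
$$n=\rho-1,\quad v=\nabla\phi,\quad V=(n,v),\quad W=(n,\nabla n,v),$$
$$\Lambda=\sqrt{2-\Delta},\quad H=|\nabla|\Lambda,\quad z=\Lambda n+i|\nabla|\phi .$$
The linearization of (1.1) is $(\partial_t+iH)z=0$. Let $\Omega=x_1\partial_2-x_2\partial_1$, and set
$$\|h\|_{\mathcal H^s}=\|(1+\Delta^2+|\Omega|)^{s/4}h\|_{L^2},\qquad N=10^6.$$

**Theorem 1.** There are $\varepsilon_0,C>0$ with the following property. Let $n_0,\phi_0$ be real Schwartz functions on $\mathbb R^2$ with
$$\|W_0\|_{\mathcal H^N}+\|\langle x\rangle^2W_0\|_{L^2}\le\varepsilon\le\varepsilon_0 . \tag{1.3}$$
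Then (1.1) has a unique global smooth solution with these data. With $L(t)=\log^C(2+|t|)$,
$$\|V(t)\|_\infty\lesssim\varepsilon L(t)\langle t\rangle^{-1},\qquad \|V(t)\|_4\lesssim\varepsilon\langle t\rangle^{-1/2},\qquad \|\phi(t)\|_\infty\lesssim\varepsilon L(t)\langle t\rangle^{-2/3}.$$
Moreover, there are $z_\pm\in H^{40}$ such that
$$\|z(t)-e^{-itH}z_\pm\|_{H^{40}}\lesssim\varepsilon L(t)\langle t\rangle^{-2/3}\qquad(\pm t\ge0).$$

No symmetry or vanishing moment is assumed. We have not optimized $N$ or the logarithms.

**Corollary 2.** Let $u_0$ be Schwartz, and suppose that $(u_0,\nabla u_0)$ satisfies (1.3) in place of $W_0$, with $\varepsilon$ small enough. Then the solution of (1.2) with $\psi(0)=1+u_0$ is global and never vanishes, and
$$\|\psi(t)-1\|_\infty\lesssim\varepsilon L(t)\langle t\rangle^{-2/3},\qquad \||\psi(t)|^2-1\|_\infty+\|\nabla\psi(t)\|_\infty\lesssim\varepsilon L(t)\langle t\rangle^{-1}.$$
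The function $z=\Lambda(|\psi|^2-1)+2i|\nabla|\arg\psi$ scatters as in Theorem 1.

### The idea

We start from the mechanism in Zhu's work on planar multispeed Klein–Gordon systems [17], which goes back to Deng [7] and Deng–Ionescu–Pausader [8]. Integration by parts along $\Omega$ reduces the resonance analysis to nearly collinear frequencies. Zhu assumes that the zero frequency is not resonant, and explains that the angular reduction degenerates there. For (1.1) the zero frequency is resonant.

We show that the degeneration is exactly compensated by the nonlinearity. Consider frequencies of sizes $a,a,c$ with $c\le a\le1$.

- At angles $\ll a$, convexity of $H$ makes the phase $\gtrsim a^2c$.
- At angles $\gtrsim a$, one angular integration by parts gains $(a^2c|x|)^{-1}$.
- As a bilinear form in $|\nabla|^{-1}z$, the quadratic nonlinearity has a symbol of size $a^2c$.

So the quadratic term is the sum of a normal-form term in the sense of Shatah [16] and a null form in the sense of Klainerman [15], with bounds that are uniform at low frequency. An algebraic splitting of this kind for Klein–Gordon systems appears in [14].

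## 2. Set-up

By time reversal we consider only forward time. We take the initial time to be $t=1$.

### Notation

A monomial $\Gamma=\partial^\alpha\Omega^k$ has *order* $\max(|\alpha|,k)$ and *weight* $|\Gamma|=|\alpha|+4k$. Put
$$\|h\|_{p,j}=\sum_{\operatorname{ord}\Gamma\le j}\|\Gamma h\|_p,\qquad \|h\|_{Z,j}=\sum_{\operatorname{ord}\Gamma\le j}\|\langle x\rangle^{3/5}\Gamma h\|_2 .$$
Since $\Delta$ and $\Omega$ commute, $\|h\|_{\mathcal H^N}\sim\sum_{|\Gamma|\le N}\|\Gamma h\|_2$, and
$$\|h\|_{2,200}\lesssim\|h\|_2^{0.999}\|h\|_{\mathcal H^N}^{0.001}. \tag{2.1}$$

Fix a radial cutoff $\chi$ equal to $1$ on $|x|\le1/4$ and to $0$ on $|x|\ge1/2$, and put $\chi_R=\chi(\cdot/R)$. Applying (2.1) to $W_0$ and to $(1-\chi_R)W_0$ for dyadic $R$ gives
$$\|W_0\|_{1,200}\lesssim\varepsilon. \tag{2.2}$$

Let $P_\lambda=\beta(|\nabla|/\lambda)$, $\lambda\in2^{\mathbb Z}$, be Littlewood–Paley projections. We write $M(D)$ for any multiplier with $|\partial^\alpha M|\lesssim_\alpha|\xi|^{-|\alpha|}$. Then $z$ is a sum of terms $M(D)W_i$, and each component of $V$ is a sum of terms $M(D)z$ and their conjugates. These relations persist after applying $\Gamma$, with no increase of order or weight, because $\Omega$ commutes with radial multipliers and $[\Omega,\partial_i]=\pm\partial_j$.

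### The equation

System (1.1) becomes
$$(\partial_t+iH)z=\mathcal N:=\mathcal L_1Q_1+\mathcal L_2Q_2+\mathcal L_2S, \tag{2.3}$$
where $\mathcal L_1=-\Lambda\operatorname{div}$, $\mathcal L_2=i|\nabla|$, and
$$Q_1=nv,\qquad Q_2=-\tfrac12|v|^2-\tfrac12g''(1)n^2+K'(1)\big(n\Delta n+\tfrac12|\nabla n|^2\big).$$
The term $S$ is a combination of $n^3$, $n^2\Delta n$ and $n|\nabla n|^2$, with coefficients smooth in $n$.

We use the following local theory from [5], also stated in [4, §1]. For $s>2$, data $(n_0,v_0)\in H^{s+1}\times H^s$ with density bounded away from zero give a unique local solution, continuous with values in that space. An irrotational solution continues as long as $\rho$ stays in a compact subset of $(0,\infty)$ and $\int(\|\Delta\rho\|_\infty+\|\operatorname{div}v\|_\infty)\,dt$ stays finite.

We work on the maximal interval on which the $H^\infty$ solution exists and $\|W\|_\infty$ is below a small fixed constant.

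**Lemma 3 (spatial tails).** If $k\ge1$ and $1\le t_0\le R^{19/20}$, then
$$\sup_{t\le t_0}\|(1-\chi_R)W\|_2\lesssim_k\|W_0\|_{L^2(|x|\ge2^{-k-2}R)}+R^{-k/100}\sup_{t\le t_0}\|W\|_{H^k}.$$
The same holds for $t_0\lesssim R^{19/20}$.

*Proof.* The energy density $e=\frac12\rho|v|^2+\int_1^\rho g+\frac12K|\nabla\rho|^2$ is comparable to $|W|^2$ and satisfies
$$\partial_te=\operatorname{div}(\rho v\,\partial_t\phi+K\,\partial_t\rho\,\nabla\rho).$$
The flux is $O(|W|(|W|+|\nabla W|))$. Hence
$$\frac d{dt}\int(1-\chi_R)^2e\lesssim R^{-1}\|(1-\chi_R)W\|_2\,\|(1-\chi_{R/2})W\|_{H^1}.$$
Use $\|h\|_{H^1}\lesssim R^{1/100}\|h\|_2+R^{(1-k)/100}\|h\|_{H^k}$. If $\tau(R)$ denotes the left side in the lemma, we obtain
$$\tau(R)\lesssim\|(1-\chi_R)W_0\|_2+R^{-1/25}\tau(R/2)+R^{-k/100}\sup_{t\le t_0}\|W\|_{H^k}.$$
Iterate $k$ times. ∎

By Lemma 3 and interpolation, $W$ is continuous in time with values in the Schwartz class. So is $\phi$, by (1.1). Thus for the profile $f=e^{itH}z$, the norm $\|f(t)\|_{Z,100}$ is finite and continuous in $t$.

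**Proposition 4 (bootstrap).** We have $\|f(1)\|_{Z,100}\le C\varepsilon$. If $\varepsilon$ is small and
$$\|f(t)\|_{Z,100}\le\sqrt\varepsilon\quad\text{on }[1,T_*], \tag{B}$$
then $\|f(t)\|_{Z,100}\le C\varepsilon$ on $[1,T_*]$, with $C$ independent of $T_*$.

The proof occupies Sections 3–7.

## 3. Linear estimates

The symbol $H(r)=r\sqrt{2+r^2}$ satisfies
$$H'\ge\sqrt2,\qquad H'\sim\langle r\rangle,\qquad H''=\frac{2r(3+r^2)}{(2+r^2)^{3/2}}\sim\min(r,1),\qquad |r^kH^{(k+2)}|\lesssim_kH''. \tag{3.1}$$

We quote from [11] and [12, §1.2] the dispersive and Strichartz estimates
$$\|e^{-itH}h\|_p\lesssim|t|^{-(1-2/p)}\|h\|_{p'},\qquad \|e^{-itH}h\|_{L^q_tL^p_x}\lesssim\|h\|_2, \tag{3.2}$$
for $2\le p<\infty$ and $\frac1p+\frac1q=\frac12$. The first also holds for $p=\infty$ on each dyadic frequency annulus, with a uniform constant.

Define
$$d_\lambda(t)=\min\big(\langle t\rangle^{-1},\lambda\langle t\rangle^{-2/3}\big),\qquad \|h\|_X=\sum_\lambda\lambda\langle\lambda\rangle\|P_\lambda h\|_\infty .$$

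**Lemma 5.** Let $t\ge0$ in (a) and (b), and $t,T\ge1$ in (c) and (d).

(a) For $|x|\le t$, and for $|x|\ge C\langle\lambda\rangle t$, the kernel of $M(D)P_\lambda e^{\pm itH}$ is $O_j\big(\lambda^2(1+\lambda t+\lambda|x|)^{-j}\big)$ for every $j$.

(b) $\|e^{-itH}P_\lambda h\|_\infty\lesssim\langle\lambda\rangle^2d_\lambda(t)\|P_\lambda h\|_1$.

(c) If $h$ is supported in $|x|\le t/2$, then $|M(D)e^{-itH}h|\lesssim t^{-8/5}\|h\|_{Z,0}$ on $|x|\le t/2$.

(d) $\displaystyle\int_T^{2T}\|e^{-itH}h\|_X\,dt\lesssim\min\big(T^{11/20}\|h\|_{H^3},\ \|h\|_{Z,5}\big)$.

*Proof.* (a) The gradient of the phase is $\gtrsim|x|+t\langle\lambda\rangle$. Its derivatives of order $k\ge2$ are $O(t\langle\lambda\rangle\lambda^{1-k})$. Integrate by parts.

(b) The frequency-localized kernel is $O(\lambda^2)$, and it is $O(t^{-1})$ by (3.2). It is also $O(\lambda^2(\lambda t)^{-1/2})$. This follows from (a) for $|x|\le t$, and from $|J_0(s)|\lesssim s^{-1/2}$ for $|x|\ge t$. A geometric mean of the last two bounds is $\lambda t^{-2/3}$.

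(c) Summing (a) over $\lambda$ bounds the kernel by $t^{-2}$ on $|x|\le t$. Also $\|h\|_1\lesssim t^{2/5}\|h\|_{Z,0}$.

(d) Hölder, Bernstein, and (3.2) with $p=20$ give
$$\int_T^{2T}\|e^{-itH}P_\lambda h\|_\infty\,dt\lesssim T^{11/20}\lambda^{1/10}\|P_\lambda h\|_2. \tag{3.3}$$
This proves the first bound. For the second it suffices to prove
$$\int_T^{2T}\|e^{-itH}P_\lambda h\|_\infty\,dt\lesssim\lambda^{-1/2}\langle\lambda\rangle\sum_{k\le5}\|\Omega^kh\|_{Z,0}, \tag{3.4}$$
and apply this to $(1-\Delta)^2h$.

The part of $h$ in $|x|>T/2$ is handled by (3.3), since $11/20<3/5$. Write the remaining part as $\sum_\nu h_\nu(r)e^{i\nu\vartheta}$. On the $\nu$-th mode, $e^{-itH}P_\lambda$ has the kernel
$$k_\nu(r,r')=\int_0^\infty e^{-itH(s)}\beta(s/\lambda)J_\nu(rs)J_\nu(r's)\,s\,ds$$
with respect to $r'dr'$. We have
$$J_\nu(s)=\sum_\pm e^{\pm is}b_\pm(s),\qquad |b_\pm|+|sb_\pm'|\lesssim\langle\nu\rangle^2\langle s\rangle^{-1/2}.$$
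To see this, split $\frac1{2\pi}\int e^{is\sin\vartheta-i\nu\vartheta}d\vartheta$ smoothly between the critical points $\pm\pi/2$ and use van der Corput's lemma. For $sb'_\pm$, first integrate by parts once, noting that $(\sin\vartheta\mp1)/\cos\vartheta$ is smooth on the corresponding piece.

So $k_\nu$ is a sum of four integrals with phases $-tH(s)\pm rs\pm r's$. Their amplitudes have total variation
$$\lesssim\langle\nu\rangle^4\lambda\langle\lambda r\rangle^{-1/2}(\lambda r')^{-1/2}.$$
Here $r'\le t/2$. If $r\le t/2$, the derivative of the phase is monotone and has size $\gtrsim t$. If $r\ge t/2$, we use that the second derivative has size $\gtrsim t\min(\lambda,1)$. In both cases van der Corput's lemma gives
$$|k_\nu(r,r')|\lesssim\langle\nu\rangle^4\langle\lambda\rangle\,t^{-1}(\lambda r')^{-1/2}.$$
Finally, $\int|h_\nu|\,r^{1/2}dr\lesssim\|\langle r\rangle^{3/5}h_\nu\|_{L^2(rdr)}$. Cauchy–Schwarz in $\nu$ gives (3.4). ∎

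**Lemma 6.** Let $t\ge1$.

(a) If $h$ is supported in $|x|\ge t/4$, then $\|P_\lambda h\|_\infty\lesssim\lambda t^{-1}(\|h\|_1+\|\Omega h\|_1)$.

(b) For $\mathcal L\in\{H,\mathcal L_1,\mathcal L_2\}$ and $1\le p\le\infty$,
$$\|\mathcal Lh\|_{p,j}\lesssim\|h\|_{p,j+4},\qquad \|[\mathcal L,\chi_t]h\|_{p,j}\lesssim t^{-1}\log(2+t)\|h\|_{p,j+4}.$$

*Proof.* (a) The modulus of the kernel of $P_\lambda$ has arc-length integral $O(\lambda)$ over every circle. Hence $\|P_\lambda h\|_\infty\lesssim\lambda\int_{t/4}^\infty\sup_{|y|=r}|h(y)|\,dr$. Now use $W^{1,1}(S^1)\subset L^\infty(S^1)$.

(b) Write $\mathcal L=\mathcal L'(1-\Delta)^2$. The kernel $k_\lambda$ of $\mathcal L'P_\lambda$ satisfies $\|k_\lambda\|_1\lesssim\lambda\langle\lambda\rangle^{-3}$ and $\|xk_\lambda\|_1\lesssim\langle\lambda\rangle^{-3}$. Thus $\mathcal L'$ is bounded on $L^p$, and
$$\|[\mathcal L',\chi_t]\|_{L^p\to L^p}\lesssim\sum_\lambda\min(\lambda,t^{-1})\langle\lambda\rangle^{-3}\lesssim t^{-1}\log(2+t).$$
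Every spatial derivative falling on $\chi_t$ gains $t^{-1}$, and $\Omega\chi_t=0$. ∎

## 4. Collinear and transversal interactions

Write $\xi_0=\xi_1+\xi_2$ and
$$B[m](h_1,h_2)(x)=\iint e^{ix\cdot\xi_0}m(\xi_1,\xi_2)\hat h_1(\xi_1)\hat h_2(\xi_2)\,d\xi_1d\xi_2 .$$
The *norm* of a bilinear operator will mean the largest of its norms
$$L^2\times L^2\to L^1,\qquad L^2\times L^\infty\to L^2,\qquad L^\infty\times L^2\to L^2.$$
We call $m$ *invariant* if it is unchanged by simultaneous rotation of $\xi_1,\xi_2$. In that case $\Omega$ obeys the Leibniz rule on $B[m]$.

Fix dyadic numbers $\lambda_0,\lambda_1,\lambda_2$ and consider the region $|\xi_j|\sim\lambda_j$. Put
$$a=\max\lambda_j,\qquad c=\min\lambda_j,\qquad b=\min(a,1).$$
If the region is nonempty, the middle $\lambda_j$ is comparable to $a$.

Let $\zeta$ be a vector $\xi_j$ with $\lambda_j=c$. If $\zeta$ is one of $\xi_1,\xi_2$, let $\eta$ be the other one. If $\zeta=\xi_0$, let $\eta=\xi_2$. Use polar coordinates $\zeta=re^{i\alpha}$, $\eta=r'e^{i\alpha'}$, and put $\gamma=\alpha-\alpha'$.

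For $0<\theta\le1$, let $\mathcal M_\theta$ be the class of symbols supported where $|\xi_j|\sim\lambda_j$ and $|\sin\gamma|\le2\theta$, which are bounded together with all their derivatives with respect to
$$c\,\partial_r,\quad a\,\partial_{r'},\quad\theta\,\partial_\alpha,\quad\theta\,\partial_{\alpha'}. \tag{4.1}$$
All bounds below are uniform in the $\lambda_j$ and $\theta$.

**Lemma 7.** If $m\in\mathcal M_\theta$, then $B[m]$ has norm $O(1)$. It also maps $L^\infty\times L^\infty\to L^\infty$ with bound $O(1/\theta)$.

*Proof.* Use a partition of unity in $\alpha'$ to split $m$ into $O(1/\theta)$ pieces $m_\nu$, corresponding to arcs of length $\theta$. In the variables $(\zeta,\eta)$, each $m_\nu$ is a bump function adapted to a product of parallel rectangles of sizes $c\times c\theta$ and $a\times a\theta$. Hence $\|\mathcal F^{-1}m_\nu\|_1\lesssim1$, and $B[m_\nu]$ satisfies all Hölder bounds. This gives the second claim.

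On the support of $m_\nu$, the third frequency has length $\sim a$ and transverse component $O(a\theta)$. So all three $\xi_j$ lie in one double sector of aperture $O(\theta)$. These sectors have bounded overlap. In the associated trilinear form, project the two $L^2$ functions to the sector and apply Cauchy–Schwarz in $\nu$. ∎

**Proposition 8.** Let $m\in a^2c\,\mathcal M_1$ be invariant. Let $\Phi=H(|\xi_0|)\pm H(|\xi_1|)\pm H(|\xi_2|)$, with any signs. Then
$$m=i\Phi\,m^{\rm nf}+m^{\rm tr},$$
where both symbols are invariant and:

(i) $m^{\rm nf}\in\langle a\rangle\mathcal M_{\theta_0}$, with $\theta_0\sim b$;

(ii) there are vector-valued bilinear operators $B_{k_1k_2}$, of norm $O(\langle a\rangle^2)$ and with output frequency $O(a)$, such that
$$x\,B[m^{\rm tr}](h_1,h_2)=\sum_{k_1+k_2\le1}B_{k_1k_2}(\Omega^{k_1}h_1,\Omega^{k_2}h_2).$$

*Proof.* Let $\theta_0=\kappa b$, where $\kappa$ is a small dyadic constant. A dyadic partition in $\sin\gamma$ gives
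$$m=a^2c\Big(m_0+\sum_{\theta_0<\theta\le1}m_\theta\Big).$$
Here $m_0\in\mathcal M_{\theta_0}$, and $m_\theta\in\mathcal M_\theta$ is supported where $|\sin\gamma|\sim\theta$. All pieces are invariant.

*The collinear part.* In this part, $O(\cdot)$ bounds include all derivatives (4.1) with $\theta=\theta_0$.

The third frequency has length $r_3\sim a$, with $r_3^2=r^2+r'^2\pm2rr'\cos\gamma$. Let $r_*\in\{r+r',|r-r'|\}$ be the value obtained on replacing $\cos\gamma$ by its sign. On the support of $m_0$ we have $r_3^2-r_*^2=O(ac\theta_0^2)$. For small $\kappa$ it follows that $r_*\sim a$ and
$$H(r_3)-H(r_*)=O(\langle a\rangle c\theta_0^2)=O(\kappa^2abc). \tag{4.2}$$

Let $\Phi_*$ be $\Phi$ with $r_3$ replaced by $r_*$. The numbers $r,r',r_*$ are $p,q,p+q$ in some order, where $p\sim a$ and $q\sim c$ are locally linear functions of $(r,r')$. Consequently
$$\pm\Phi_*=pq\int_0^1\!\!\int_0^1H''(sp+s'q)\,ds\,ds'+2e_1H(p)+2e_2H(q),\qquad e_1,e_2\in\{0,1\}.$$
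All three terms are nonnegative. By (3.1), each controls its own derivatives (4.1), and the first is comparable to $abc$.

Choose $\kappa$ small. Then (4.2) gives $|\Phi|\gtrsim abc$, and the derivatives (4.1) of $\Phi$ are $\lesssim|\Phi|$. Since $a/b\lesssim\langle a\rangle$, the symbol $m^{\rm nf}=a^2c\,m_0/(i\Phi)$ satisfies (i).

*The transversal part.* Let $\Omega_j=\xi_j^\perp\cdot\nabla_{\xi_j}$. Cramer's rule gives
$$(\xi_2\Omega_1-\xi_1\Omega_2)e^{ix\cdot\xi_0}=i(\xi_1\wedge\xi_2)\,x\,e^{ix\cdot\xi_0}.$$
Since $\xi_1\wedge\xi_2=\pm rr'\sin\gamma$, the symbol $\tilde m=m_\theta/(\xi_1\wedge\xi_2)$ lies in $(ac\theta)^{-1}\mathcal M_\theta$. It is invariant, so $\Omega_2\tilde m=-\Omega_1\tilde m$. Integration by parts therefore gives
$$xB[m_\theta](h_1,h_2)=iB[\xi_2\tilde m](\Omega h_1,h_2)-iB[\xi_1\tilde m](h_1,\Omega h_2)+iB[\xi_0\Omega_1\tilde m](h_1,h_2).$$

The first two symbols lie in $(c\theta)^{-1}\mathcal M_\theta$. For the third there are two cases.

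- If $\zeta$ is an input, then $\Omega_1$ is $\partial_\alpha$ or $\partial_{\alpha'}$. It costs $1/\theta$, and $|\xi_0|\lesssim a$.
- If $\zeta=\xi_0$, then $\Omega_1=\xi_1^\perp\cdot\nabla_\zeta$. It costs $a/(c\theta)$, but $|\xi_0|\sim c$.

In both cases the third symbol lies in $(c\theta^2)^{-1}\mathcal M_\theta$. Put $m^{\rm tr}=a^2c\sum_\theta m_\theta$. Then (ii) follows from Lemma 7, because
$$a^2c\sum_{\theta>\theta_0}(c\theta^2)^{-1}\lesssim a^2/b^2\lesssim\langle a\rangle^2.\qquad∎$$

## 5. Decay and convergence

Assume (B) and fix $T\in[1,T_*]$. In this section
$$1\le t\le\min(2T,T_*),\qquad I=[T,\min(2T,T_*)].$$
We write $A\lessapprox A'$ for $A\le C\log^C(2+T)\,A'$. For quantities that do not depend on $T$, we may take $T=t$.

### Step 1. Direct consequences of (B)

We have
$$\|V\|_{2,100}+\|V\|_{\infty,98}+t^{1/2}\|V\|_{4,100}+t^{3/5}\sum_{\operatorname{ord}\Gamma\le100}\|\Gamma V\|_{L^2(|x|\le t/2)}\lesssim\sqrt\varepsilon. \tag{5.1}$$
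The first two bounds follow from unitarity and Sobolev embedding. The third follows from (3.2) and $\|h\|_{4/3}\lesssim\|h\|_{Z,0}$. For the fourth, split $\Gamma f$ at $|x|=t/2$. Use the $L^2$ bound on the outer part and Lemma 5(c) on the inner part.

Put $w_\lambda=\lambda^{-1}P_\lambda z$ and $\dot w_\lambda=(\partial_t+iH)w_\lambda=\lambda^{-1}P_\lambda\mathcal N$. Define
$$[w]_{p,j}=\sup_{\lambda,\ k\le j}\langle\lambda\rangle^j\|\Omega^kw_\lambda\|_p .$$
Every term of $\mathcal N$ has a derivative in front, so the $L^4$ bound in (5.1) gives $[\dot w]_{2,90}\lesssim\varepsilon/t$. Bernstein's inequality and (2.2) give $[w(1)]_{2,90}\lesssim\varepsilon$. By Duhamel's formula,
$$[w]_{2,90}+t[\dot w]_{2,90}\lessapprox\varepsilon. \tag{5.2}$$

### Step 2. A normal form in the region $|x|\gtrsim t$

Write $w^+=w$ and $w^-=\bar w$. Expressing $V$ through $z$, we obtain
$$\mathcal N_2:=\mathcal L_1Q_1+\mathcal L_2Q_2=\sum_{\pm,\pm}\ \sum_{\lambda_0,\lambda_1,\lambda_2}B[m](w_{\lambda_1}^\pm,w_{\lambda_2}^\pm).$$
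Each symbol $m$ is invariant, and is a sum of products of standard dyadic symbols in $\xi_0,\xi_1,\xi_2$. Its size is $O(\langle a\rangle\lambda_0\lambda_1\lambda_2)$, so $m\in\langle a\rangle a^2c\,\mathcal M_1$.

Let $\mathcal N_{\rm low}$ be the sum of the terms with $c<1/T$. To the other terms apply Proposition 8, with $\Phi=H(|\xi_0|)\mp H(|\xi_1|)\mp H(|\xi_2|)$. Suppressing indices, put
$$\mathcal B_0=\sum B[m^{\rm nf}](w,w),\qquad \mathcal N_{\rm tr}=\sum B[m^{\rm tr}](w,w),$$
$$\mathcal C=\sum\big(B[m^{\rm nf}](\dot w,w)+B[m^{\rm nf}](w,\dot w)\big).$$
Then $\mathcal N_2=\mathcal N_{\rm low}+\mathcal N_{\rm tr}+(\partial_t+iH)\mathcal B_0-\mathcal C$. With $\mathcal B=(1-\chi_t)\mathcal B_0$, this gives
$$(\partial_t+iH)(z-\mathcal B)=F:=F_{\rm in}+F_{\rm out}, \tag{5.3}$$
where $F_{\rm in}=\sum_i\mathcal L_i(\chi_tQ_i)$ and
$$F_{\rm out}=(1-\chi_t)(\mathcal N_{\rm low}+\mathcal N_{\rm tr}-\mathcal C)+[\partial_t+iH,\chi_t]\mathcal B_0-\sum_i[\mathcal L_i,\chi_t]Q_i+\mathcal L_2S.$$

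Let $(p,p^*)=(1,2)$ or $(2,\infty)$, and let $j\le80$. We claim that
$$\|\mathcal B_0\|_{p,j+4}+t\Big(\|\mathcal N_{\rm low}\|_{p,j}+\|(1-\chi_t)\mathcal N_{\rm tr}\|_{p,j}+\|\mathcal C\|_{p,j}\Big)\lessapprox\varepsilon\,[w]_{p^*,j+10}. \tag{5.4}$$

To prove this, distribute $\Omega^k$ by the Leibniz rule. Each spatial derivative costs at most $\langle a\rangle$. Estimate one input in $L^2$ by (5.2), choosing $\dot w$ if it is present, and the other in $L^{p^*}$. Since $\max(\lambda_1,\lambda_2)\sim a$, the inputs gain $\langle a\rangle^{-j-10}$. The terms are then summed as follows.

- In $\mathcal B_0$ and $\mathcal C$ the operators have norm $O(\langle a\rangle^2)$. There are $O(1)$ triples for each $(a,c)$, and $\sum_{1/T\le c\le a}\langle a\rangle^{-1}\lessapprox1$.
- For $\mathcal N_{\rm tr}$, after applying $\Omega^k$ write $1-\chi_t=\frac{(1-\chi_t)x}{|x|^2}\cdot x$. The first factor and all its spatial derivatives are $O(1/t)$. Proposition 8(ii) gives operators of norm $O(\langle a\rangle^3)$, and we sum as before.
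- In $\mathcal N_{\rm low}$ the operators have norm $O(\langle a\rangle a^2c)$ by Lemma 7. Summing over $c<1/T$ gains $1/T\lesssim1/t$.

This proves (5.4).

### Step 3. Pointwise decay

By (5.1),
$$\|Q_i\|_{1,84}\lesssim\varepsilon,\qquad\|\chi_tQ_i\|_{1,84}\lesssim\varepsilon t^{-6/5},\qquad\|S\|_{1,84}\lesssim\varepsilon t^{-1}.$$
The last bound uses $L^2\times L^4\times L^4$. Together with Lemma 6(b) and (5.4) for $p=1$, this gives
$$\|\mathcal B\|_{1,80}+t\|F\|_{1,80}\lessapprox\varepsilon .$$

Apply Lemma 5(b) to Duhamel's formula for (5.3), using (2.2) and
$$\int_1^td_\lambda(t-s)\,\frac{ds}s\lessapprox d_\lambda(t).$$
This bounds $z-\mathcal B$. To bound $\mathcal B(t)$ itself, apply Lemma 6(a) to $(1-\Delta)^{40}\Omega^k\mathcal B$. We obtain
$$\|\Omega^kP_\lambda z\|_\infty+\|\Omega^kP_\lambda\mathcal B\|_\infty\lessapprox\varepsilon\langle\lambda\rangle^{-78}d_\lambda(t)\qquad(k\le78).$$
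Consequently
$$\|V\|_{\infty,70}+\|\mathcal B\|_{\infty,70}\lessapprox\varepsilon t^{-1},\qquad [w]_{\infty,70}\lessapprox\varepsilon t^{-2/3}. \tag{5.5}$$

### Step 4. Convergence of the profile

By (5.1) and (5.5),
$$\|Q_i\|_{2,64}\lesssim\varepsilon t^{-1},\qquad\|\chi_tQ_i\|_{2,64}\lessapprox\varepsilon t^{-8/5},\qquad\|S\|_{2,64}\lessapprox\varepsilon t^{-2}.$$
Lemma 6(b) and (5.4) with $p=2$ now give
$$\|\mathcal B_0\|_{2,60}\lessapprox\varepsilon t^{-2/3},\qquad\|F_{\rm out}\|_{2,60}\lessapprox\varepsilon t^{-5/3},\qquad\|F_{\rm in}\|_{2,60}\lessapprox\varepsilon t^{-8/5}. \tag{5.6}$$

We need to improve the last bound. On $I$ write
$$z=e^{-itH}f(T)+y+\mathcal B,\qquad y(t)=-e^{-i(t-T)H}\mathcal B(T)+\int_T^te^{-i(t-s)H}F(s)\,ds. \tag{5.7}$$
By (5.6),
$$\|\mathcal B(T)\|_{2,60}+\int_I\|F\|_{2,60}\,dt\lessapprox\varepsilon T^{-3/5}. \tag{5.8}$$

Let $\operatorname{ord}\Gamma\le60$. We estimate $M(D)\Gamma z$ in the space-time norm $L^4(\{t\in I,\ |x|\le t/2\})$.

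- The part of $\Gamma f(T)$ in $|x|\le T/2$ contributes $O(\sqrt\varepsilon\,T^{3/4-8/5})$, by Lemma 5(c).
- The rest of $\Gamma f(T)$, and $y$, contribute $\lessapprox\sqrt\varepsilon\,T^{-3/5}$. This follows from (B), (5.8) and the $L^4_{t,x}$ Strichartz estimate.
- Interpolating between (5.5) and (5.6), $\mathcal B$ contributes $\lessapprox\varepsilon T^{1/4-5/6}=\varepsilon T^{-7/12}$.

Thus $\Gamma V$ is $\lessapprox\sqrt\varepsilon\,T^{-7/12}$ in this norm. It follows that
$$\int_I\|F_{\rm in}\|_{2,40}\,dt\lessapprox\varepsilon T^{1/2-7/6}=\varepsilon T^{-2/3}.$$
Returning to (5.7), we conclude that
$$\sup_{t\in I}\|f(t)-f(T)\|_{2,40}\lessapprox\varepsilon T^{-2/3}. \tag{5.9}$$

### Step 5. Decay of the gradient without logarithms

We claim that
$$\int_I\|z\|_X\,dt\lesssim\sqrt\varepsilon. \tag{5.10}$$
Use (5.7). By Lemma 5(d) and (B), the free wave contributes $O(\sqrt\varepsilon)$. By Lemma 5(d), Minkowski's inequality and (5.8), $y$ contributes $\lessapprox\varepsilon T^{11/20-3/5}$.

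For $\mathcal B$, use the $L^\infty\times L^\infty$ bound of Lemma 7. One derivative absorbs its loss, since $a/\theta_0\lesssim\langle a\rangle$. Hence
$$\|\nabla\mathcal B_0\|_{W^{2,\infty}}\lessapprox[w]_{\infty,70}^2\lessapprox\varepsilon t^{-4/3}.$$
The same bound holds for $\nabla\mathcal B$, because terms with a derivative on $\chi_t$ are controlled by (5.6). Splitting the sum defining $X$ at $\lambda=1/t$ gives
$$\|\mathcal B\|_X\lessapprox\|\nabla\mathcal B\|_{W^{2,\infty}}+t^{-1}\|\mathcal B\|_\infty\lessapprox\varepsilon t^{-4/3}.$$
The contributions of $y$ and $\mathcal B$ carry negative powers of $T$, which absorb the logarithms. This proves (5.10).

## 6. The energy estimate

**Lemma 9.** Let $h$ be vector-valued, and let $h_1,\dots,h_J$ be components of $h$, possibly repeated. If $|\Gamma_i|\le s$ for each $i$ and $\sum_i|\Gamma_i|\le s+3$, then
$$\Big\|\prod_{i=1}^J\Gamma_ih_i\Big\|_2\lesssim\|h\|_{\infty,4}^{J-1}\|h\|_{\mathcal H^s}.$$

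*Proof.* If some $|\Gamma_i|=s$, use Hölder's inequality. Suppose now that all $|\Gamma_i|<s$.

For dyadic $\mu\ge1$ put $S_\mu=\chi(|\nabla|/\mu)\chi(|\Omega|/\mu^4)$. The second factor is an average of rotations against a kernel bounded in $L^1$. Let $\Delta_1=S_1$ and $\Delta_\mu=S_\mu-S_{\mu/2}$ for $\mu\ge2$. Bernstein's inequalities on $\mathbb R^2$ and on the circle give
$$\|\Gamma\Delta_\mu h\|_2\lesssim\mu^{|\Gamma|-s}\|h\|_{\mathcal H^s},\qquad\|\Gamma\Delta_\mu h\|_\infty\lesssim\mu^{|\Gamma|-4}\|h\|_{\infty,4}.$$
Decompose every factor, and relabel so that $\mu_1\ge\mu_2\ge\cdots$. Put the first factor in $L^2$ and sum over $\mu_1$. The remaining coefficient is at most $C\mu_2^3\prod_{i\ge2}\mu_i^{-4}$, which is summable. ∎

By the chain rule, if $\Theta$ is smooth near $0$, $\Theta(0)=0$ and $\|h\|_{\infty,4}$ is small, then
$$\|\Theta(h)\|_{\mathcal H^N}\lesssim\|h\|_{\mathcal H^N}. \tag{6.1}$$

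**Proposition 10.** Under (B), $\|W(t)\|_{\mathcal H^N}+\|f(t)\|_{\mathcal H^N}\lesssim\varepsilon t$.

*Proof.* We adapt the gauge method of [5, 4]. Put
$$\ell=\int_1^\rho\sqrt{K(s)/s}\,ds,\qquad A(\ell)=\sqrt{\rho K(\rho)},\qquad G(\ell)=g(\rho),$$
and let $q=\phi+i\ell$ and $U=(\ell,\nabla\ell,v)$. By (6.1), $\|U\|_{\mathcal H^N}\sim\|W\|_{\mathcal H^N}$. System (1.1) becomes
$$\partial_tq+\tfrac12\nabla q\cdot\nabla q+iA\Delta q+G=0 .$$

Let $\Gamma=\Delta^j\Omega^k$ with $0<2j+4k\le N$. Put $Y=\Gamma q$ and $D_t=\partial_t+v\cdot\nabla$. Define $\sigma(\ell)>0$ by $\sigma'/\sigma=(1+2jA')/A$ and $\sigma(0)=1$. Then
$$D_tY+i\frac A\sigma\operatorname{div}(\sigma\nabla Y)+G'\operatorname{Im}Y=-\mathcal R,\qquad\mathcal R=R_1+iR_2+R_3,$$
where
$$\begin{aligned}R_1&=\tfrac12\Gamma(\nabla q\cdot\nabla q)-\nabla q\cdot\nabla Y,\\ R_2&=\Gamma(A\Delta q)-A\Delta Y-2j\nabla A\cdot\nabla Y,\\ R_3&=\Gamma G-G'\,\Gamma\ell.\end{aligned}$$

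Consider
$$\mathcal E_\Gamma=\frac12\int\sigma\Big(|\nabla Y|^2+\frac{G'}A(\operatorname{Im}Y)^2\Big)dx .$$
When we differentiate its first part, the second-order term contributes a purely imaginary integral, which drops out. The term $G'\operatorname{Im}Y$ contributes
$$\int G'\operatorname{Im}Y\,\operatorname{div}(\sigma\nabla\operatorname{Re}Y)\,dx.$$
Differentiating the second part produces the negative of this integral. Since $D_t\ell=-A\operatorname{div}v$, we obtain
$$|\mathcal E_\Gamma'|\lesssim\|\nabla v\|_\infty\mathcal E_\Gamma+\mathcal E_\Gamma^{1/2}\|\mathcal R\|_{H^1}. \tag{6.2}$$

We claim that $\mathcal R$ and $\nabla\mathcal R$ are sums of products of at least two factors $\Gamma_iU$, with smooth coefficients depending on $\ell$, such that:

- the total weight is at most $N+2$, and each weight is at most $N$;
- if one factor has weight $N$, then another is $\partial^\alpha U$ with $1\le|\alpha|\le2$.

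We check the three remainders in turn.

1. $R_1$ consists of terms $\nabla\Gamma_1q\cdot\nabla\Gamma_2q$ with $|\Gamma_i|\ge1$ and $|\Gamma_1|+|\Gamma_2|\le N$. After one more derivative, weight $N$ occurs only when the other factor is $\partial U$.
2. $R_3$ consists of products of at least two factors $\Gamma_i\ell$, with $|\Gamma_i|\ge1$ and total weight at most $N$. The same reasoning applies.
3. $R_2$ consists of terms $\Gamma_1A\cdot\Gamma_2\Delta q$ with $|\Gamma_1|\ge2$ and $|\Gamma_1|+|\Gamma_2|\le N$. After one more derivative, the second factor has weight $N$ in $U$ only if the first is $\partial^2A$. If the first contains a derivative of $\ell$ of weight at least $N$, then the second is $\partial U$ or $\partial^2U$. A derivative of $\ell$ of weight $N+1$ contains a spatial derivative, so it has weight $N$ in $\nabla\ell$.

This proves the claim. Use Hölder's inequality on products containing a factor of weight $N$, and Lemma 9 with $s=N-1$ on the others. Since $\|\nabla U\|_{W^{1,\infty}}\lesssim\|z\|_X$,
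$$\|\mathcal R\|_{H^1}\lesssim\|z\|_X\|U\|_{\mathcal H^N}+\|U\|_{\infty,4}\|U\|_{\mathcal H^{N-1}}. \tag{6.3}$$

Let $E^2=\int e+\sum_\Gamma\mathcal E_\Gamma$, so that $E\sim\|U\|_{\mathcal H^N}$. Conservation of $\int e$ gives $\|U\|_2\lesssim\varepsilon$. Hence $\|U\|_{\mathcal H^{N-1}}\lesssim\varepsilon^{1/N}E^{1-1/N}$. By (5.5), $\|U\|_{\infty,4}\lesssim\varepsilon t^{-1}\log^C(2+t)$. Now (6.2), (6.3) and Young's inequality give
$$E'\lesssim\big(\|z\|_X+\varepsilon t^{-1}\big)E+\varepsilon^2t^{-1}\log^{CN}(2+t).$$
By (5.10), $\int_1^t\|z\|_X\lesssim\sqrt\varepsilon\log(2t)$. Gronwall's inequality yields
$$E(t)\lesssim\varepsilon\,t^{C\sqrt\varepsilon}\log^{CN+1}(2+t)\lesssim\varepsilon t.$$
Finally, $\|f\|_{\mathcal H^N}=\|z\|_{\mathcal H^N}\lesssim\|W\|_{\mathcal H^N}$. ∎

## 7. Conclusion of the proofs

### Proof of Proposition 4

Interpolate between (5.9) and Proposition 10 using (2.1), and sum over dyadic time intervals. Since $\frac23(0.999)-0.001>0.66$,
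$$\|f(t)-f(t_0)\|_{2,100}\lesssim\varepsilon\,t_0^{-0.66}\qquad(1\le t_0\le t\le T_*). \tag{7.1}$$
In particular $\|f(t)\|_{2,100}\lesssim\varepsilon$.

Let $R$ be large and put $t_0=\min(t,R^{19/20})$. We claim that
$$\|(1-\chi_R)f(t_0)\|_2\lesssim\varepsilon R^{-0.8}. \tag{7.2}$$
Split $f(t_0)=e^{it_0H}\sum M(D)W_i(t_0)$ into three frequency ranges.

- Frequencies $\lambda\le R^{-0.9}$ contribute $O(\varepsilon R^{-0.9}\log^CR)$, by (5.2).
- Frequencies $\lambda\ge R^{1/100}$ contribute $O(R^{-2}\|W(t_0)\|_{H^{200}})=O(\varepsilon/R)$, by Proposition 10.
- For the remaining frequencies, write $W=(1-\chi_{R/4})W+\chi_{R/4}W$. The first piece has $L^2$ norm $O(\varepsilon/R)$, by Lemma 3 with $k=200$, (1.3) and Proposition 10. The second is supported at distance at least $R/8\gg\langle\lambda\rangle t_0$ from the support of $1-\chi_R$. Since $\lambda R\ge R^{0.1}$, Lemma 5(a) bounds its contribution by $O(\varepsilon/R)$.

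This proves (7.2). By (2.1) and Proposition 10,
$$\|(1-\chi_R)f(t_0)\|_{2,100}\lesssim\varepsilon R^{-0.7}.$$
Either $t_0=t$, or (7.1) applies with $t_0=R^{19/20}$. In both cases
$$\|(1-\chi_R)f(t)\|_{2,100}\lesssim\varepsilon R^{-0.627}.$$
Since $0.627>3/5$, summation over dyadic $R$ gives $\|f(t)\|_{Z,100}\lesssim\varepsilon$.

At $t=1$ this argument uses only (1.3) and (2.2), and does not need (B). This proves the initial bound as well. ∎

### Proof of Theorem 1

For small $\varepsilon$, Proposition 4 and continuity give $\|f(t)\|_{Z,100}\lesssim\varepsilon$ on the whole maximal interval. Then $\|W\|_{W^{2,\infty}}\lesssim\varepsilon$ there, so the continuation criterion shows that the solution is global.

The $L^\infty$ bound for $V$ is (5.5), and the $L^4$ bound follows from (3.2). By (5.2), (5.5) and Bernstein's inequality,
$$\|P_\lambda\phi\|_\infty\lesssim\|w_\lambda\|_\infty\lesssim\varepsilon\log^C(2+t)\min\big(\lambda,\ \langle\lambda\rangle^{-70}t^{-2/3}\big).$$
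Summing over $\lambda$ gives the bound for $\phi$. Summing (5.9) over dyadic $T$ shows that $f(t)$ converges in $H^{40}$ at the stated rate. It remains only to shift the initial time back to $0$. ∎

### Proof of Corollary 2

Take $K=1/\rho$, $n_0=|1+u_0|^2-1$ and $\phi_0=2\arg(1+u_0)$. These data are Schwartz. By (6.1) they satisfy (1.3) with $C\varepsilon$ in place of $\varepsilon$.

Theorem 1 gives a global solution of (1.1). Then $\sqrt\rho\,e^{i\phi/2}$ solves (1.2), and it equals $\psi$ by uniqueness in $1+C_tH^2$. All the assertions follow from Theorem 1. ∎
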